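\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,enumitem,slashed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Quantitative regularity of a supercritical wave equation]
{Quantitative regularity of a supercritical wave equation\\ with arbitrary large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $\varepsilon$-regularity theorem for the defocusing wave equation in $\R^{1+3}$
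$$\Phi_{tt}-\Delta\Phi+\Phi|\Phi|^{p-1}=0$$
for every $p>5$, without symmetry. It assumes an a priori bound on the local energy, which may be arbitrarily large and may miss the scaling of the equation by a small power. As a consequence, a solution exceeds the free wave with the same data by a factor of at most $\exp(C(1+A)^C)$, where $A$ bounds the critical Lebesgue norm of its gradient. For smooth compactly supported data of any size, either the solution scatters or $A$ grows at a definite rate. This rate is a power of $|\log(T-t)|$ if the solution blows up at time $T$, and a power of $t$ if it is global.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns real-valued solutions of the defocusing wave equation in $\R^{1+3}$
\begin{subequations}\label{eq:main}
\begin{equation}
\Phi_{tt}-\Delta\Phi+\Phi|\Phi|^{p-1}=0,\qquad p>5,
\end{equation}
with initial data
\begin{equation}
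(\Phi,\partial_t\Phi)(0)=(\Phi_0,\Phi_1)\in C_c^\infty(\R^3)\times C_c^\infty(\R^3).
\end{equation}
\end{subequations}
The data are not assumed to be small or symmetric. We write $[0,T_+)$ for the lifespan of the classical solution.

Our aim is to measure how large a solution must become if it fails to disperse. The relevant notion of size comes from the symmetry
\begin{equation}\label{eq:scaling}
\Phi(t,x)\mapsto\lambda^{a}\Phi(\lambda t,\lambda x),\qquad a=\frac{2}{p-1}.
\end{equation}
It preserves the norm of $\dot H^{s_c}\times\dot H^{s_c-1}$, where $s_c=\frac32-a$. Since $s_c>1$, the conserved energy does not control this norm. The symmetry also preserves the weaker quantity
\begin{equation}\label{eq:A}
A(t)=\sup_{0\le t'\le t}\|\partial\Phi(t')\|_{L^{q_c}(\R^3)},\qquad q_c=\frac{3(p-1)}{p+1},
\end{equation}
where $\partial=(\partial_t,\nabla)$. Indeed $\dot H^{s_c-1}\subset L^{q_c}$, so a lower bound on $A$ is also a lower bound on the supremum of the critical Sobolev norm.

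Here is a short form of our result. The full statements are Theorems \ref{thm:eps} and \ref{thm:global}.

\begin{theorem}\label{thm:rough}
For every $p>5$ there is $c>0$ such that every solution of \eqref{eq:main} satisfies one of the following.
\begin{enumerate}
\item $T_+=\infty$ and $\Phi$ scatters.
\item $T_+<\infty$ and $A(t)\ge|\log(T_+-t)|^{c}$ for all $t$ close to $T_+$.
\item $T_+=\infty$ and $A(t)\ge t^{c}$ for all large $t$.
\end{enumerate}
\end{theorem}

\subsection{Previous work}
For $p=5$, global regularity is due to Struwe \cite{Struwe} for radial data and to Grillakis \cite{Grillakis} in general. For $p>5$, global solutions have been constructed for special classes of large data by Krieger--Schlag \cite{KS}, Beceanu--Soffer \cite{BS} and Dong--Wyatt--Zhao \cite{DWZ}. The last of these works is our starting point. Its data combine a dispersed piece with a short pulse, and are large in every $\dot H^s$ with $s\ge0$ but small in $L^{3(p-1)/2}$.

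Singularities do form in related problems. Tao \cite{Tao16} constructed discretely self-similar blow-up for defocusing systems in $\R^{1+3}$, for every $p>5$. Shao--Wei--Zhang obtained blow-up in dimensions $d\ge4$ for large odd powers, first for complex-valued \cite{SWZ1} and then for real-valued solutions \cite{SWZ2}. Cadiot--Ionescu--Palasek \cite{CIP} found real discretely self-similar singularities in dimensions $d\ge6$. These constructions do not cover \eqref{eq:main}.

The results closest to ours concern arbitrary solutions with bounded critical Sobolev norm. Such solutions scatter by the work of Kenig--Merle \cite{KM} in the radial case, and of Killip--Visan \cite{KV} without symmetry when $p$ is an odd integer. For radial solutions, Duyckaerts--Kenig--Merle \cite{DKM} treated the focusing sign, and Duyckaerts--Roy \cite{DR} and Duyckaerts--Yang \cite{DY} showed that the critical norm of a non-scattering solution tends to infinity. All these proofs use compactness, and they give neither an explicit bound nor a rate.

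Rates are known for some other equations. For radial Schr\"odinger equations we refer to Merle--Rapha\"el \cite{MR} and Bulut \cite{Bulut}. For the Navier--Stokes equations, Tao \cite{Tao21} made the theorem of Escauriaza--Seregin--\v{S}ver\'ak \cite{ESS} quantitative, with a triple exponential bound and a triple logarithmic rate. Barker--Prange \cite{BP} obtained a single logarithm under a Type I assumption. We are not aware of an earlier rate for \eqref{eq:main} without symmetry.

\subsection{Main result and the proof}
Let $\Phi_L$ be the free wave with data $(\Phi_0,\Phi_1)$. We set
\[
F=\frac{|\Phi|^{p+1}}{p+1},\qquad e=\frac12|\partial\Phi|^2+F,\qquad E=\int_{\R^3}e\,dx,\qquad \sigma=1-2a\in(0,1).
\]
The scale-invariant local energy is
\[
\cE(t,x,r)=r^{-\sigma}\int_{B(x,r)}e(t,y)\,dy .
\]
Our main result says that if $\cE$ is small at one time and one scale, then $\Phi$ obeys the pointwise bound dictated by that scale.

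\begin{theorem}[$\varepsilon$-regularity]\label{thm:eps}
For every $p>5$ there are $\epsilon_0\in(0,\sigma)$ and $C_*\ge1$ with the following property. Let $t\in[0,T_+)$, $x\in\R^3$, $r>0$ and $M\ge2$. Assume that
\begin{subequations}
\begin{align}
\cE(t',x',\rho)&\le M\max(1,r/\rho)^{\epsilon_0}&&\text{for all } t'\in[0,t],\ x'\in\R^3,\ \rho>0,\label{eq:hyp1}\\
|\Phi_L(t',x')|&\le r^{-a}&&\text{whenever } t'\ge0 \text{ and } |x'-x|\le t-t'\le r.\label{eq:hyp2}
\end{align}
\end{subequations}
If $\cE(t,x,r)\le M^{-C_*}$, then $|\Phi(t,x)|\le M^{C_*}r^{-a}$.
\end{theorem}

To state the consequences, we define for $\epsilon\ge0$
\[
\cM_\epsilon(t)=\sup\big\{\rho^{\epsilon}\,\cE(t',x,\rho):\ 0\le t'<t,\ x\in\R^3,\ 0<\rho\le1\big\}.
\]
This quantity is supercritical when $\epsilon>0$. If $T_+<\infty$, we call $x_*$ a \emph{singular point} when $\Phi$ is unbounded in every neighbourhood of $(T_+,x_*)$.

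\begin{theorem}[Global dynamics]\label{thm:global}
Let $p>5$. There are $c,C>0$, depending only on $p$, such that the following hold.
\begin{enumerate}
\item For every $t<T_+$,
\begin{equation}\label{eq:maxprinciple}
\|\Phi(t)\|_{L^\infty(\R^3)}\le\exp\big(C(1+A(t))^C\big)\,\|\Phi_L\|_{L^\infty([0,t]\times\R^3)}.
\end{equation}
\item If $T_+<\infty$, then $A(t)\ge|\log(T_+-t)|^c$ for all $t$ close to $T_+$.
\item Suppose that $T_+<\infty$ and $\cM_\epsilon(T_+)<\infty$ for some $\epsilon\in[0,\epsilon_0]$. Then there are $c_0,r_0>0$ such that, at every singular point $x_*$,
\begin{equation}\label{eq:concentration}
\cE(t,x_*,r)\ge c_0\,r^{C_*\epsilon}\qquad\text{whenever } 3(T_+-t)\le r\le r_0.
\end{equation}
The set of singular points has upper Minkowski dimension at most $\sigma+C_*\epsilon$. If $\epsilon=0$, then for all $t$ close to $T_+$,
\begin{equation}\label{eq:sharp}
\|(\Phi,\partial_t\Phi)(t)\|_{\dot H^{s_c}\times\dot H^{s_c-1}}\ge c_0|\log(T_+-t)|^{1/2}.
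\end{equation}
\item There is a time $t_*$, depending on the data, such that if $\cM_{\epsilon_0}(\bar t)\le\bar t^{\,\epsilon_0}$ for a single $\bar t\in[t_*,T_+)$, then $T_+=\infty$. Moreover $\Phi\in L^{2(p-1)}([0,\infty)\times\R^3)$, and $\Phi$ scatters to a free wave in $\dot H^1\times L^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (iv) goes beyond the scaling of the equation by a power. By \eqref{eq:supercrit} below, a global solution scatters as soon as it is bounded in $\dot H^{s}\times\dot H^{s-1}$ for the supercritical exponent $s=s_c-\epsilon_0/(p+1)$. Note also that the free flow is unbounded on $\dot W^{1,q_c}\times L^{q_c}$. The profile decompositions behind \cite{KM,KV} are therefore not available for the norm in parts (i) and (ii).
\end{remark}

\begin{remark}
A self-similar singularity leaves a tail of size $|x-x_*|^{-a}$ in the region $T_+-t\le|x-x_*|\le1$. Such a tail has bounded $\cE$, and its critical Sobolev norm is of size $|\log(T_+-t)|^{1/2}$. Thus \eqref{eq:sharp}, and the single exponential in \eqref{eq:maxprinciple}, match what self-similar blow-up would produce.
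\end{remark}

\begin{remark}
We do not decide whether alternatives (ii) and (iii) of Theorem \ref{thm:rough} actually occur. Our estimates use little more than the positivity and homogeneity of the potential, so in view of \cite{Tao16} one should not expect them to exclude blow-up. The exponents $c$ and $\epsilon_0$ are computable but small. The defocusing sign is essential to the proof.
\end{remark}

\paragraph{\textbf{Outline and novel ideas in the proof}}
We show that a large value of $\Phi$ forces the energy to concentrate at every larger scale, up to the scale of the free wave. The argument has three parts.\smallskip

\textit{Part I: Decay along causal curves.}
The Morawetz estimate prevents potential energy from staying near a straight timelike line. A concentrating solution may instead follow a curve which is only Lipschitz and whose speed may approach that of light. Our key estimate, Proposition \ref{prop:key}, gains a power of the tube radius along \emph{every} causal curve.

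To prove it we subdivide the curve repeatedly and attach a causal diamond to each chord. We pair the energy-momentum of the diamond with the chord. The sum of these pairings never increases under subdivision. If the curve is nearly straight in the rest frame of the chord, the Morawetz estimate makes the sum drop by almost the optimal factor. If it is not, the curve loses a fixed amount of proper time. Many losses of the second kind make the curve nearly null, and then the energy flux through null planes gives the gain.

That a Lipschitz curve is straight at most scales is familiar from the work of Jones \cite{Jones}. Killip and Visan \cite{KV} used the energy flux to rule out luminal motion. The new point is the Lorentz invariant bookkeeping, in which a step that is not straight costs no constant.\smallskip

\textit{Part II: Backward chains.}
By Kirchhoff's formula and the energy flux, a large value of $\Phi$ is caused by another large value nearby on its backward light cone. Iterating, we obtain a causal polygon along which potential energy concentrates. By Part I, this polygon cannot stay at small scales for long. It therefore reaches any prescribed larger scale within a comparable time, which proves Theorem \ref{thm:eps}.\smallskip

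\textit{Part III: Counting scales.}
A critical norm bounds the number of scales at which energy concentrates, and this gives \eqref{eq:maxprinciple}. The scheme of propagating concentration backwards and then summing over scales comes from \cite{Tao21,BP}. We need no Carleman estimates, and the concentration we obtain is polynomial in $M$.

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and recalls the basic estimates. Section \ref{sec:curves} proves the decay estimate along causal curves. Theorem \ref{thm:eps} is proved in Section \ref{sec:chains}, and Theorems \ref{thm:global} and \ref{thm:rough} in Section \ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We use the Minkowski metric $m=\mathrm{diag}(-1,1,1,1)$ and write $z=(t,x)$. The relation $z\le z'$ means that $z'-z$ is future causal. Unless stated otherwise, constants depend only on $p$, and $C$ may change from line to line. When $N\ge2$, such constants can be absorbed into powers $N^C$. We often use
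\[
0<a<\tfrac12,\qquad a(p-1)=2,\qquad a(p+1)=3-\sigma .
\]
We say that $\mathbf H(\bar t,\lambda,N)$ holds if $N\ge2$ and
\[
\cE(t,x,\rho)\le N\qquad\text{for all } t\in[0,\bar t\,],\ x\in\R^3,\ \rho\ge\lambda .
\]

The energy-momentum tensor
\[
\mathbb T_{\alpha\beta}=\partial_\alpha\Phi\,\partial_\beta\Phi-m_{\alpha\beta}\big(\tfrac12\partial^\gamma\Phi\,\partial_\gamma\Phi+F\big)
\]
is divergence free, and $\mathbb T(X,Y)\ge0$ for future causal vectors $X,Y$. An \emph{achronal surface} is the graph $\Sigma=\{(h(y),y):y\in S\}$ of a $1$-Lipschitz function on a Borel set $S\subset\R^3$. For a constant vector $X$, its flux is
\[
\cF(\Sigma,X)=\int_S\mathbb T\big(X,(1,\nabla h)\big)\,dy .
\]
The flux is linear in $X$ and does not depend on the inertial frame. If $X$ is future causal, then so is $2X^0\partial_t-X$. Hence
\begin{equation}\label{eq:fluxpos}
0\le\cF(\Sigma,X)\le2X^0\cF(\Sigma,\partial_t),\qquad \int_SF(h(y),y)\,dy\le\cF(\Sigma,\partial_t).
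\end{equation}
A \emph{diamond} is a set $D=\{z:z_-\le z\le z_+\}$ with $z_+-z_-$ future timelike. In its rest frame, $D=\{|t|+|y|\le R\}$, and we call $\Sigma_D=\{t=0,\ |y|\le R\}$ its \emph{equator}.

\subsection{Standard results}

\begin{lemma}[Local theory \cite{Sogge}]\label{lem:local}
Problem \eqref{eq:main} has a unique maximal $C^2$ solution. It has finite speed of propagation and conserves $E$. If $T_+<\infty$, then $\Phi$ is unbounded on $[0,T_+)\times\R^3$. Moreover, $|\Phi_L|\le C_{\mathrm{data}}(1+t)^{-1}$ and
\begin{equation}\label{eq:kirchhoff}
\Phi(t,x)=\Phi_L(t,x)-\frac1{4\pi}\int_{|y|\le t}\big(\Phi|\Phi|^{p-1}\big)(t-|y|,x+y)\,\frac{dy}{|y|}.
\end{equation}
\end{lemma}

\begin{lemma}[Energy flux]\label{lem:flux}
Let $\bar t<T_+$, and let $\Sigma\subset[0,\bar t\,]\times\R^3$ be an achronal surface.
\begin{enumerate}
\item If $t_0\in[0,\bar t\,]$ and $\Sigma\subset[t_0-r,t_0+r]\times B(x,r)$, then
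\[\cF(\Sigma,\partial_t)\le\int_{B(x,2r)}e(t_0,y)\,dy.\]
\item If $\Sigma$ lies in a diamond $D\subset[0,\bar t\,]\times\R^3$ and $X$ is future causal, then $\cF(\Sigma,X)\le\cF(\Sigma_D,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), set $h=t_0$ outside $B(x,2r)$ and extend $h$ to a $1$-Lipschitz function on $\R^3$ with values in $[0,\bar t\,]$. For (ii), work in the rest frame of $D$, set $h=0$ on the sphere $|y|=R$, and extend $h$ to a $1$-Lipschitz function on the ball. Its graph lies in $D$. In both cases the extended graph and the flat ball have the same boundary, so they have the same flux by the divergence theorem. The flux density is nonnegative, and the claims follow.
\end{proof}

\begin{lemma}[Distant sources]\label{lem:far}
Let $\bar t,t<T_+$, $x\in\R^3$ and $R>0$, and put
\[
I_R=\int_{\{|y|\ge R,\ 0\le t-|y|\le\bar t\}}|\Phi|^p(t-|y|,x+y)\,\frac{dy}{|y|}.
\]
Then $I_R\lesssim E^{\frac p{p+1}}R^{-\frac{p-2}{p+1}}$. If $\mathbf H(\bar t,R,N)$ holds, then $I_R\lesssim NR^{-a}$.
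\end{lemma}

\begin{proof}
Let $S_\rho$ be the part of the domain where $\rho\le|y|\le2\rho$. By H\"older's inequality, its contribution is at most
\[
C\rho^{-\frac{p-2}{p+1}}\Big(\int_{S_\rho}F(t-|y|,x+y)\,dy\Big)^{\frac p{p+1}}.
\]
By \eqref{eq:fluxpos} and Lemma \ref{lem:flux}(i), the last integral is at most $E$. Under $\mathbf H(\bar t,R,N)$ it is also at most $CN\rho^\sigma$. Since $\sigma p-(p-2)=-a(p+1)$, both bounds follow by summing over $\rho=2^jR$, $j\ge0$.
\end{proof}

\begin{lemma}[Local energy and critical norms]\label{lem:norms}
Let $\theta=q_c/2=3/(3-\sigma)$ and $\vec\Phi=(\Phi,\partial_t\Phi)$. For all $t<T_+$ and $x\in\R^3$,
\begin{equation}\label{eq:ltheta}
\sup_{r>0}\cE(t,x,r)+\Big(\sum_{j\in\mathbb Z}\cE(t,x,2^j)^\theta\Big)^{1/\theta}\lesssim(1+A(t))^{p+1}.
\end{equation}
If $\cE(t,x,r)\le M$ for all $r>0$, where $M\ge1$, then
\begin{equation}\label{eq:lone}
\sum_{j\in\mathbb Z}\cE(t,x,2^j)\lesssim M\|\vec\Phi(t)\|^2_{\dot H^{s_c}\times\dot H^{s_c-1}}.
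\end{equation}
If $0\le\epsilon<\sigma$ and $s=s_c-\epsilon/(p+1)$, then
\begin{equation}\label{eq:supercrit}
\cM_\epsilon(t)\lesssim1+\sup_{t'\le t}\|\vec\Phi(t')\|^{p+1}_{\dot H^{s}\times\dot H^{s-1}}.
\end{equation}
\end{lemma}

\begin{proof}
$\bullet$ We first prove \eqref{eq:ltheta}. We have $(p+1)\theta=3/a$ and $\dot W^{1,q_c}\subset L^{3/a}$, so $\|e(t)\|_{L^\theta}\lesssim(1+A(t))^{p+1}$. H\"older's inequality on the annuli $U_i=\{2^{i-1}\le|y-x|<2^i\}$ gives
\[
\cE(t,x,2^j)\lesssim\sum_{i\le j}2^{-\sigma(j-i)}\|e(t)\|_{L^\theta(U_i)}.
\]
Young's inequality bounds the sum in \eqref{eq:ltheta}, and the sum controls the supremum.

$\bullet$ We next prove \eqref{eq:lone}. The kinetic part of the sum is comparable to $\int|\partial\Phi|^2|y-x|^{-\sigma}dy$. Since $\sigma/2=s_c-1$, Hardy's inequality bounds it by $C\|\partial\Phi\|^2_{\dot H^{s_c-1}}$. For the potential part, let
\[
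b_j=\Big(2^{-j\sigma}\int_{B(x,2^j)}|\Phi|^{p+1}\,dy\Big)^{\frac1{p+1}},\qquad c_k=2^{ks_c}\|P_k\Phi\|_{L^2},
\]
where $P_k$ are the Littlewood--Paley projections. Bernstein's inequality in $L^\infty$ and in $L^{p+1}$ gives
\[
b_j\lesssim\sum_kc_k\min\big(2^{a(j+k)},2^{-\sigma(j+k)/(p+1)}\big).
\]
Thus $\sum b_j^2\lesssim\|\Phi\|_{\dot H^{s_c}}^2$, and we conclude because $b_j^{p+1}\lesssim Mb_j^2$.

$\bullet$ Finally, by the Sobolev and H\"older inequalities,
\[
\int_{B(x,\rho)}|\partial\Phi|^2\lesssim\rho^{\sigma-\frac{2\epsilon}{p+1}}\|\partial\Phi\|_{\dot H^{s-1}}^2,\qquad
\int_{B(x,\rho)}F\lesssim\rho^{\sigma-\epsilon}\|\Phi\|_{\dot H^s}^{p+1}.
\]
This gives \eqref{eq:supercrit}.
\end{proof}

\section{Decay of the potential energy along causal curves}\label{sec:curves}

Under $\mathbf H(\bar t,\rho,N)$, a tube of radius $\rho$ and duration $|J|$ carries at most $N|J|\rho^\sigma$ of spacetime potential energy. The goal of this section is to improve this by a power.

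\begin{proposition}\label{prop:key}
There is $\delta=\delta(p)\in(0,1)$ with the following property. Let $J$ be a compact interval whose concentric dilate $9J$ lies in $[0,\bar t\,]$, where $\bar t<T_+$. Let $\gamma:J\to\R^3$ be $1$-Lipschitz, let $0<\rho\le|J|$, and assume $\mathbf H(\bar t,\rho,N)$. Then
\begin{equation}\label{eq:key}
\int_J\int_{|y-\gamma(t)|\le\rho}F\,dy\,dt\lesssim N|J|\rho^\sigma\Big(\frac\rho{|J|}\Big)^\delta .
\end{equation}
\end{proposition}

\subsection{A local Morawetz estimate}
We use the multiplier of \cite{Sterbenz,MS}. Subtracting a constant from $\Phi$ makes the resulting bound linear in the local energy.

\begin{lemma}\label{lem:morawetz}
Let $\Phi$ be a $C^2$ solution of the equation on $\{|t|+|y|\le R\}$, and let $E_0=\int_{|y|\le R}e(0,y)\,dy$. Then for $0<\rho\le R/4$,
\[
\int_{-R/4}^{R/4}\int_{|y|\le\rho}e\,dy\,dt\lesssim\rho E_0 .
\]
\end{lemma}

\begin{proof}
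By \eqref{eq:scaling} we may take $R=4$. Write $r=|y|$ and $B_k=B(0,k)$. Then $\int_{B_3}e(t)\le E_0$ for $|t|\le1$. Let $\bar\Phi$ be the mean of $\Phi(0)$ over $B_3$, and put $v=\Phi-\bar\Phi$. By the inequalities of Jensen, Poincar\'e and Hardy,
\begin{equation}\label{eq:poincare}
|\bar\Phi|^{p+1}+\sup_{|t|\le1}\big(\|v(t)\|^2_{H^1(B_3)}+\|r^{-1}v(t)\|^2_{L^2(B_3)}\big)\lesssim E_0 .
\end{equation}
Let $G(r)=\chi(r)\,r/(r+\rho)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and vanishing on $[2,\infty)$. Multiply the equation by $Z=G\,\partial_rv+\frac Grv$ and integrate by parts in $y$. With $\slashed\nabla$ the angular gradient, we obtain
\begin{align*}
-\frac d{dt}\int v_tZ\,dy=\int\Big[&\frac{G'}2(v_t^2+v_r^2)+\Big(\frac Gr-\frac{G'}2\Big)|\slashed\nabla v|^2-\frac12\Delta\Big(\frac Gr\Big)v^2\\
&+\Big((p-1)\frac Gr-G'\Big)F-\frac Gr\,\bar\Phi\,\Phi|\Phi|^{p-1}\Big]dy .
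\end{align*}
In $B_1$ we have
\[
G'=\frac\rho{(r+\rho)^2}\le\frac Gr=\frac1{r+\rho},\qquad -\Delta\Big(\frac Gr\Big)=\frac{2\rho}{r(r+\rho)^3}\ge0 .
\]
Since $|\bar\Phi||\Phi|^p\le F+C|\bar\Phi|^{p+1}$, the integrand in $B_1$ is at least $G'e-Cr^{-1}|\bar\Phi|^{p+1}$. Outside $B_1$ all coefficients are bounded uniformly in $\rho\le1$. By \eqref{eq:poincare}, the contribution of that region is $O(E_0)$, and so is $\int v_tZ\,dy$. Integrating over $|t|\le1$ gives $\int_{-1}^1\int_{B_1}G'e\lesssim E_0$. The lemma follows because $G'\ge(4\rho)^{-1}$ for $r\le\rho$.
\end{proof}

\subsection{Diamonds along a curve}
Let $J$ and $\gamma$ be as in Proposition \ref{prop:key}, and assume that $\gamma$ has Lipschitz constant strictly less than $1$. For $I=[t_-,t_+]\subset J$, set $z_\pm=(t_\pm,\gamma(t_\pm))$. Define the chord, its proper length and its diamond by
\[
X_I=z_+-z_-,\qquad \tau_I=\sqrt{|I|^2-|\gamma(t_+)-\gamma(t_-)|^2},\qquad D_I=\{z:z_--4X_I\le z\le z_++4X_I\}.
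\]
Note that $D_I\subset9J\times\R^3$. We track the two quantities
\[
\cA_I=\cF(\Sigma_{D_I},X_I),\qquad Y_I=(\tau_I/|I|)^{1/2}\in(0,1].
\]
In the rest frame of $X_I$ we have $D_I=\{|t|+|y|\le\frac92\tau_I\}$, and $\cA_I$ is $\tau_I$ times the energy on the equator. No time slice of $D_I$ in this frame has more energy than the equator. Since Lebesgue measure is Lorentz invariant,
\begin{equation}\label{eq:FinD}
\int_{D_I}F\,dz\le9\cA_I .
\end{equation}

Fix an integer $K\ge100$. The \emph{children} $I_1,\dots,I_K$ of $I$ are its $K$ consecutive subintervals of length $|I|/K$.

\begin{definition}
The interval $I$ is \emph{straight} if $\tau_{I_j}\ge(1-K^{-4})\tau_I/K$ for every $j$, and \emph{bent} otherwise.
\end{definition}

\begin{lemma}[One subdivision]\label{lem:step}
There is a constant $C_0$, independent of $K$, such that the following hold.
\begin{enumerate}
\item For every $I$, we have $\sum_j\cA_{I_j}\le\cA_I$ and $\frac1K\sum_jY_{I_j}\le Y_I$.
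\item If $I$ is bent, then $\frac1K\sum_jY_{I_j}\le(1-\frac18K^{-9})Y_I$.
\item If $I$ is straight, then $\sum_j\cA_{I_j}\le C_0K^{-1}\cA_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\bullet$ We first prove (i) and (ii). The endpoints of the chord $X_{I_j}$ lie causally between $z_-$ and $z_+$, and $X_I-X_{I_j}$ is future causal. Hence $D_{I_j}\subset D_I$. By Lemma \ref{lem:flux}(ii) and linearity,
\[
\sum_j\cA_{I_j}\le\sum_j\cF(\Sigma_{D_I},X_{I_j})=\cF(\Sigma_{D_I},X_I)=\cA_I .
\]
Put $w_j=K\tau_{I_j}/\tau_I$, so that $Y_{I_j}=\sqrt{w_j}\,Y_I$. The reverse triangle inequality gives $\frac1K\sum w_j\le1$. From $\sqrt w=\frac{1+w}2-\frac12(1-\sqrt w)^2$ we get
\[
\frac1K\sum_j\sqrt{w_j}\le1-\frac1{2K}\sum_j(1-\sqrt{w_j})^2 .
\]
This completes (i). If $I$ is bent, then $1-\sqrt{w_j}\ge\frac12K^{-4}$ for some $j$, which gives (ii).

$\bullet$ We now prove (iii). Work in the rest frame of $X_I$, centred at the midpoint of the chord, and write $\tau=\tau_I$. Let $(s_j,y_j)$, $0\le j\le K$, be the subdivision points. Thus $s_0=-\tau/2$, $s_K=\tau/2$ and $y_0=0$. The increments $d_j=s_j-s_{j-1}$ satisfy $d_j\ge\tau_{I_j}$ and $\sum d_j=\tau$. Straightness therefore gives
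\[
d_j-\tau_{I_j}\le\tau-\sum_i\tau_{I_i}\le K^{-4}\tau,\qquad d_j\le\tau-\sum_{i\ne j}\tau_{I_i}\le\frac{2\tau}K .
\]
It follows that $|y_j-y_{j-1}|^2=d_j^2-\tau_{I_j}^2\le4K^{-5}\tau^2$, and so $|y_j|\le\tau/K$ for all $j$.

Fix $s\in[s_{j-1},s_j]$. The diamond $D_{I_j}$ has height $9d_j$, and its lower tip lies in $|y|\le9\tau/K$. Its points therefore satisfy $|t-s|\le10\tau/K$ and $|y|\le27\tau/K$, so that
\[
D_{I_j}\subset\{|t-s|+|y|\le40\tau/K\}\subset D_I .
\]
By \eqref{eq:fluxpos} and Lemma \ref{lem:flux}(ii),
\[
\cA_{I_j}\le2d_j\,\cF(\Sigma_{D_{I_j}},\partial_t)\le2d_j\int_{|y|\le40\tau/K}e(s,y)\,dy .
\]
Average over $s\in[s_{j-1},s_j]$, sum in $j$, and apply Lemma \ref{lem:morawetz} with $R=\frac92\tau$. Since $E_0=\cA_I/\tau$, we obtain
\[
\sum_j\cA_{I_j}\le2\int_{-\tau/2}^{\tau/2}\int_{|y|\le40\tau/K}e\,dy\,ds\lesssim\frac\tau K\cdot\frac{\cA_I}\tau .\qedhere
\]
\end{proof}

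\subsection{Proof of the decay estimate}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Replacing $\gamma$ by $\lambda\gamma$ and letting $\lambda\uparrow1$, we may assume that $\gamma$ has Lipschitz constant less than $1$.

\smallskip
\noindent\textbf{Step 1: Choice of parameters.}
Since $\sigma<1$, we can fix $\eta\in(0,1)$ such that
\begin{equation}\label{eq:eta}
(1-\eta)^2\ge\sigma(1+\eta)+\eta .
\end{equation}
Next fix $K\ge100$ with $C_0\le K^\eta$. Define $\mu\in(0,1)$ by $K^{-\mu}=1-\frac18K^{-9}$, and put $\nu=\mu\eta$. After increasing $\rho$ by a bounded factor, we may assume that for some integer $n\ge0$,
\[
\rho=\zeta h|J|,\qquad\text{where } h=K^{-n}\text{ and }\zeta=h^\nu .
\]

Let $\mathcal G$ be the family of the $K^n$ intervals obtained by subdividing $J$ a total of $n$ times. Each $I\in\mathcal G$ satisfies $|I|=h|J|$ and $\rho=\zeta|I|$. Let $b(I)$ be the number of bent intervals among the $n$ ancestors of $I$. Lemma \ref{lem:step} and induction on the generation give
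\begin{equation}\label{eq:martingales}
\sum_{I\in\mathcal G}K^{(1-\eta)(n-b(I))}\cA_I\le\cA_J,\qquad h\sum_{I\in\mathcal G}K^{\mu b(I)}Y_I\le1 .
\end{equation}
The diamond $D_J$ lies in the product of $9J$ with a ball of radius $13|J|$. By \eqref{eq:fluxpos} and Lemma \ref{lem:flux}(i),
\begin{equation}\label{eq:top}
\cA_J\lesssim N|J|^{1+\sigma}.
\end{equation}

For $I=[t_-,t_+]\in\mathcal G$, let $\mathcal T_I=\{(t,y):t\in I,\ |y-\gamma(t)|\le\rho\}$. The lag $g_I=|I|-|\gamma(t_+)-\gamma(t_-)|$ satisfies
\begin{equation}\label{eq:lag}
\frac{\tau_I^2}{2|I|}\le g_I\le\frac{\tau_I^2}{|I|}.
\end{equation}
We split $\mathcal G$ into three classes.

\smallskip
\noindent\textbf{Step 2: Nearly null intervals.}
Let $\mathcal G_1$ consist of those $I$ with $\tau_I^2\le\zeta|I|^2$. For these, $g_I\le\rho$. Choose a unit vector $\omega$ with $\omega\cdot(\gamma(t_+)-\gamma(t_-))=|\gamma(t_+)-\gamma(t_-)|$. The function $t-\omega\cdot\gamma(t)$ is increasing, and it changes by $g_I$ on $I$. Hence $\mathcal T_I$ is covered by the null planes $t=\omega\cdot y+s$, with $s$ in an interval of length $3\rho$.

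Also $\mathcal T_I\subset I\times B(\gamma(t_-),3|I|)$. By \eqref{eq:fluxpos} and Lemma \ref{lem:flux}(i), the integral of $F\,dy$ over the intersection of $\mathcal T_I$ with each plane is $O(N|I|^\sigma)$. Thus
\[
\sum_{I\in\mathcal G_1}\int_{\mathcal T_I}F\lesssim\sum_{I\in\mathcal G_1}N\rho|I|^\sigma\le N|J|\rho^\sigma\zeta^{1-\sigma}.
\]

\smallskip
\noindent\textbf{Step 3: Intervals with many bent ancestors.}
Let $\mathcal G_2$ consist of those $I\notin\mathcal G_1$ with $b(I)\ge\eta n$. For these, $Y_I\ge\zeta^{1/4}$ and $K^{\mu b(I)}\ge\zeta^{-1}$. The second bound in \eqref{eq:martingales} shows that their total length is at most $\zeta^{3/4}|J|$. Using $\mathbf H(\bar t,\rho,N)$ at each time, we get
\[
\sum_{I\in\mathcal G_2}\int_{\mathcal T_I}F\le N|J|\rho^\sigma\zeta^{3/4}.
\]

\smallskip
\noindent\textbf{Step 4: Intervals with few bent ancestors.}
Let $\mathcal G_3$ consist of the remaining intervals. For these, \eqref{eq:lag} gives $g_I\ge\rho/2$. Hence $4X_I+(0,w)$ is future causal whenever $|w|\le\rho$, and so $\mathcal T_I\subset D_I$. Since $b(I)<\eta n$, the bounds \eqref{eq:FinD}, \eqref{eq:martingales} and \eqref{eq:top} yield
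\[
\sum_{I\in\mathcal G_3}\int_{\mathcal T_I}F\lesssim h^{(1-\eta)^2}N|J|^{1+\sigma}
=N|J|\rho^\sigma h^{(1-\eta)^2-\sigma(1+\nu)}\le N|J|\rho^\sigma h^\eta .
\]
The last step uses \eqref{eq:eta} and $\nu\le\eta$.

Since $\rho/|J|=h^{1+\nu}$, Steps 2--4 prove \eqref{eq:key} with $\delta=\frac\nu{1+\nu}\min(1-\sigma,\frac34)$.
\end{proof}

\section{Backward propagation of concentration}\label{sec:chains}

In this section we prove Theorem \ref{thm:eps}. To a point $z$ with $\Phi(z)\neq0$ we attach the length scale
\[
\ell(z)=|\Phi(z)|^{-1/a}.
\]
All points below have nonnegative time coordinate. We set $\kappa=2^{-(p+2)/2}$.

\subsection{Peaks and their sources}

\begin{definition}
A point $z=(t,x)$ with $\Phi(z)\ne0$ is a \emph{peak} if $|\Phi(z')|\le2|\Phi(z)|$ for all $z'=(t',x')\le z$ with $t-t'\le\kappa\ell(z)$.
\end{definition}

We locate peaks by a doubling argument, as in \cite{PQS}.

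\begin{lemma}\label{lem:doubling}
If $\Phi(z)\neq0$, there is a peak $z'\le z$ with $\ell(z')\le\ell(z)$ and $t-t'\le\ell(z)$.
\end{lemma}

\begin{proof}
If $z$ is not a peak, we can move into its causal past, by a time at most $\kappa\ell(z)$, to a point where $|\Phi|$ is more than twice as large. There $\ell$ is smaller by a factor at least $2^{1/a}\ge4$. We repeat this step. The process stops because $\Phi$ is bounded on $[0,t]\times\R^3$, and the total time used is at most $\frac43\kappa\ell(z)$.
\end{proof}

\begin{lemma}[The source of a peak]\label{lem:source}
There is $C_1\ge1$ with the following property. Let $z=(t,x)$ be a peak and $\ell=\ell(z)$. Assume $\mathbf H(t,\ell,N)$ and $|\Phi_L(z)|\le\frac12|\Phi(z)|$, and put $\Lambda=N^{C_1}$.
\begin{enumerate}
\item There is a peak $z'\le z$ with $\kappa\ell\le t-t'\le\Lambda\ell$ and $\ell(z')\le\Lambda\ell$.
\item The box $\cQ=[\max(0,t-\Lambda\ell),t]\times B(x,\Lambda\ell)$ satisfies $\int_\cQ F\,dz\ge\Lambda^{-1}\ell^{1+\sigma}$.
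\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} we may assume $\ell=1$. We split the integral in \eqref{eq:kirchhoff}. Since $z$ is a peak, the region $|y|\le\kappa$ contributes at most $2^{p-1}\kappa^2=\frac18$. By Lemma \ref{lem:far}, the region $|y|\ge R$ contributes at most $\frac18$ if $R=(CN)^{1/a}$ with $C$ large. The free wave contributes at most $\frac12$. Writing $\psi(y)=\Phi(t-|y|,x+y)$, we conclude that
\begin{equation}\label{eq:shell}
\int_S|\psi|^p\,dy\ge\kappa,\qquad\text{where } S=\{\kappa\le|y|\le\min(t,R)\}.
\end{equation}

$\bullet$ We first prove (i). Since $|S|\le N^C$, there is $y\in S$ with $|\psi(y)|\ge N^{-C}$. The corresponding point of the cone has $\ell\le N^C$. Applying Lemma \ref{lem:doubling} to it gives (i).

$\bullet$ We next prove (ii). By Lemma \ref{lem:flux}(i), $\int_S|\psi|^{p+1}\le N^C$. H\"older's inequality gives
\[
\int_S|\psi|^p\le\Big(\int_S|\psi|\Big)^{\frac1p}\Big(\int_S|\psi|^{p+1}\Big)^{\frac{p-1}p},
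\]
so \eqref{eq:shell} implies $\int_S|\psi|\ge N^{-C'}$ for some $C'$. Let $\cQ'=[\max(0,t-R),t]\times B(x,R)$. For $0<s\le\kappa$,
\[
\int_S\big|\Phi(t-|y|+s,x+y)-\psi(y)\big|\,dy\le(s|S|)^{1/2}\|\partial_t\Phi\|_{L^2(\cQ')}\le s^{1/2}N^C .
\]
The right side is at most $\frac12N^{-C'}$ for $s\le N^{-C''}$, with $C''$ large. Integrating over these $s$ gives $\int_{\cQ'}|\Phi|\ge N^{-C}$. By H\"older's inequality $\int_{\cQ'}F\ge N^{-C}$, and (ii) follows for large $C_1$.
\end{proof}

\subsection{Chains of peaks}
Put $\epsilon_1=\delta/(12C_1)$. In this subsection we assume that, for some $N\ge2$ and $\bar t<T_+$,
\begin{equation}\label{eq:chainhyp}
\cE(t,x,\rho)\le N\max(1,\rho^{-\epsilon_1})\qquad\text{for all } t\in[0,\bar t\,],\ x\in\R^3,\ \rho>0 .
\end{equation}
At a peak of scale $\ell$, Lemma \ref{lem:source} then applies with $\Lambda=\Lambda(\ell)$, where
\[
\Lambda(\ell)=\Lambda_*\max(1,\ell^{-C_1\epsilon_1}),\qquad\Lambda_*=N^{C_1}.
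\]
The function $\Lambda(\ell)$ is nonincreasing, and $\Lambda(\ell)\ell\le\Lambda_*$ for $\ell\le1$.

A \emph{chain} is a sequence of peaks $z_k=(t_k,x_k)$, $0\le k\le n$, with $t_0\le\bar t$ and scales $\ell_k=\ell(z_k)$, such that for each $k<n$:
\begin{itemize}
\item $\ell_k\le1$ and $|\Phi_L(z_k)|\le\frac12|\Phi(z_k)|$;
\item $z_{k+1}$ is a peak given by Lemma \ref{lem:source}(i) applied at $z_k$.
\end{itemize}

\begin{proposition}[Chains are short]\label{prop:chain}
There is $C_2=C_2(p)$ such that every chain satisfies $t_0-t_n\le N^{C_2}$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the piecewise linear curve with $\gamma(t_k)=x_k$. It is $1$-Lipschitz because $z_{k+1}\le z_k$. Let $J$ be the middle ninth of $[t_n,t_0]$, so that $9J=[t_n,t_0]$. We may assume $|J|\ge4\Lambda_*$.

Let $\mathcal K$ be the set of $k<n$ for which $[t_k-\Lambda(\ell_k)\ell_k,t_k]\subset J$. This interval contains $[t_{k+1},t_k]$ and has length at most $\Lambda_*$. Hence the intervals with $k\in\mathcal K$ cover all points of $J$ at distance at least $\Lambda_*$ from its endpoints. For dyadic $\lambda\le1$, let $n_\lambda$ be the number of $k\in\mathcal K$ with $\lambda\le\ell_k<2\lambda$. Then
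\begin{equation}\label{eq:cover}
\frac{|J|}2\le\sum_{\lambda\le1}2\Lambda(\lambda)\,\lambda\,n_\lambda .
\end{equation}

Fix $\lambda$, write $\Lambda=\Lambda(\lambda)$, and consider the boxes $\cQ_k$ of Lemma \ref{lem:source}(ii) for the $n_\lambda$ indices in question. They have three properties.
\begin{itemize}
\item Each satisfies $\int_{\cQ_k}F\ge\Lambda^{-1}\lambda^{1+\sigma}$.
\item Each lies in the tube $\{t\in J,\ |y-\gamma(t)|\le\rho\}$, where $\rho=4\Lambda\lambda\le|J|$.
\item They overlap at most $C\Lambda$ times, since their durations are at most $2\Lambda\lambda$ and their top times are $\kappa\lambda$-separated.
\end{itemize}
By \eqref{eq:chainhyp}, $\mathbf H(\bar t,\rho,\Lambda)$ holds. Proposition \ref{prop:key} therefore gives
\[
n_\lambda\Lambda^{-1}\lambda^{1+\sigma}\lesssim\Lambda^2|J|^{1-\delta}(\Lambda\lambda)^{\sigma+\delta}.
\]
As $\sigma+\delta\le2$, we get $\lambda n_\lambda\lesssim\Lambda^5\lambda^\delta|J|^{1-\delta}$. We insert this in \eqref{eq:cover} and use $\Lambda(\lambda)^6=\Lambda_*^6\lambda^{-\delta/2}$ to find
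\[
|J|\lesssim\Lambda_*^6|J|^{1-\delta}\sum_{\lambda\le1}\lambda^{\delta/2}\lesssim\Lambda_*^6|J|^{1-\delta}.
\]
Thus $|J|\lesssim N^{6C_1/\delta}$.
\end{proof}

\subsection{Proof of the $\varepsilon$-regularity theorem}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
\noindent\textbf{Step 1: Normalisation.}
Put $N=M^2$ and $\Lambda_*=N^{C_1}$. Choose $C_3=C_3(p)\ge1$ so large that, for all $M\ge2$,
\begin{equation}\label{eq:C3}
M^{C_3}\ge4\big(1+N^{C_2}+\Lambda_*^2\big),\qquad M^{C_3}\ge2^{1/a}\Lambda_* .
\end{equation}
Set $\epsilon_0=\min(\epsilon_1,1/C_3,\sigma/2)$ and $C_*=4C_1+C_3+1$. The statement is invariant under \eqref{eq:scaling}, so we may assume $r=M^{C_3}$. Then $r^{\epsilon_0}\le M$, and \eqref{eq:hyp1} implies \eqref{eq:chainhyp} with $\bar t=t$.

Suppose that $|\Phi(t,x)|>M^{C_*}r^{-a}$. We show that $\cE(t,x,r)>M^{-C_*}$.

\smallskip
\noindent\textbf{Step 2: Construction of a chain.}
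We have $\ell(t,x)\le1$. Lemma \ref{lem:doubling} gives a peak $z_0\le(t,x)$ with $\ell_0\le1$ and $t-t_0\le1$.

Suppose that a chain $z_0,\dots,z_n$ has been constructed. Then $\ell_n\le\Lambda_*$, and Proposition \ref{prop:chain} gives
\begin{equation}\label{eq:near}
|x-x_n|\le t-t_n\le1+N^{C_2}\le r/4 .
\end{equation}
By \eqref{eq:hyp2} and \eqref{eq:C3},
\[
|\Phi_L(z_n)|\le r^{-a}\le\tfrac12\Lambda_*^{-a}\le\tfrac12|\Phi(z_n)| .
\]
Hence Lemma \ref{lem:source} applies at $z_n$. If $\ell_n\le1$, it extends the chain by one more peak.

Each extension lowers the time by at least $\kappa\|\Phi\|_{L^\infty([0,t]\times\R^3)}^{-1/a}>0$, and all times are nonnegative. So after finitely many extensions we reach a peak $z_n$ with $1<\ell_n\le\Lambda_*$.

\smallskip
\noindent\textbf{Step 3: Energy at scale $r$.}
We apply Lemma \ref{lem:source}(ii) at this last peak, with $\Lambda=\Lambda_*$. There is a time $t'\ge0$ in $[t_n-\Lambda_*^2,t_n]$ such that
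\[
\int_{B(x_n,\Lambda_*^2)}e(t',y)\,dy\ge\Lambda_*^{-2}\ell_n^\sigma\ge\Lambda_*^{-2}.
\]
By \eqref{eq:C3} and \eqref{eq:near}, this ball lies in $B(x,r/2)$, and $t-t'\le r/2$. Lemma \ref{lem:flux}(i) then gives
\[
\cE(t,x,r)\ge r^{-\sigma}\Lambda_*^{-2}=M^{-\sigma C_3-4C_1}>M^{-C_*}.\qedhere
\]
\end{proof}

\section{Global dynamics}\label{sec:global}

We now deduce Theorems \ref{thm:global} and \ref{thm:rough}. We may assume that the data are nonzero.

\subsection{The a priori bound}

\begin{proof}[Proof of Theorem \ref{thm:global}(i)]
Let $W=\|\Phi_L\|_{L^\infty([0,t]\times\R^3)}$ and $M=C(1+A(t))^{p+1}$, with $C$ large. By \eqref{eq:ltheta}, hypothesis \eqref{eq:hyp1} holds for every $r$, and $\sum_j\cE(t,x,2^j)^\theta\le M^\theta$ for every $x$. Fix $x$ with $\Phi(t,x)\ne0$. By Theorem \ref{thm:eps}, we have $\cE(t,x,2^j)>M^{-C_*}$ for every integer $j$ such that
\[
W\le2^{-ja}<M^{-C_*}|\Phi(t,x)| .
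\]
There are consequently at most $M^{(C_*+1)\theta}$ such integers. Hence
\[
\frac1a\log_2\frac{|\Phi(t,x)|}{M^{C_*}W}\le M^{(C_*+1)\theta}+1,
\]
which gives \eqref{eq:maxprinciple}.
\end{proof}

\subsection{Finite time blow-up}
In this subsection $T_+<\infty$, and $W=\|\Phi_L\|_{L^\infty([0,\infty)\times\R^3)}$.

\begin{proof}[Proof of Theorem \ref{thm:global}(ii)]
Fix $t<T_+$, and put $H=W+\|\Phi\|_{L^\infty([0,t]\times\R^3)}$ and $N=C(1+A(t))^{p+1}$. We estimate $\Phi$ at a time $t'\in(t,T_+)$ by \eqref{eq:kirchhoff}.

Consider first the sources at times up to $t$. Those with $|y|\le H^{-1/a}$ contribute at most $H/2$. By \eqref{eq:ltheta} and Lemma \ref{lem:far}, the others contribute $O(NH)$. The sources at later times have $|y|\le t'-t$. Therefore $U(t')=\|\Phi\|_{L^\infty([t,t']\times\R^3)}$ satisfies
\[
U(t')\le C'NH+\tfrac12(T_+-t)^2U(t')^p,\qquad U(t)\le H,
\]
with $C'\ge1$. If $(T_+-t)^2(2C'NH)^{p-1}<1$, a continuity argument gives $U\le2C'NH$ up to time $T_+$. This contradicts Lemma \ref{lem:local}. Combining with \eqref{eq:maxprinciple}, we obtain
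\[
(T_+-t)^{-a}\le2C'NH\le W\exp\big(C(1+A(t))^C\big).
\]
The claim follows for any $c<1/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}(iii)]
Let $M_0=2+E+\cM_\epsilon(T_+)$ and $0<r\le\min(1,T_+,W^{-1/a})$. Then \eqref{eq:hyp1} holds for all times with $M=M_0r^{-\epsilon}$, and \eqref{eq:hyp2} holds as well.

Let $x_*$ be a singular point, and take $(t_k,x_k)\to(T_+,x_*)$ with $|\Phi(t_k,x_k)|\to\infty$. By Theorem \ref{thm:eps}, $\cE(t_k,x_k,r)>M^{-C_*}$ for large $k$. If $T_+-r\le t<T_+$, then Lemma \ref{lem:flux}(i) gives, for large $k$,
\[
\int_{B(x_*,3r)}e(t,y)\,dy\ge\int_{B(x_k,r)}e(t_k,y)\,dy\ge M_0^{-C_*}r^{\sigma+C_*\epsilon}.
\]
This proves \eqref{eq:concentration}. Taking $t=T_+-r$, we also see that there are at most $EM_0^{C_*}r^{-\sigma-C_*\epsilon}$ disjoint balls of radius $3r$ centred at singular points. This is the dimension bound.

Finally let $\epsilon=0$. A singular point exists by Lemma \ref{lem:local} and the compact support of $\Phi$. We sum \eqref{eq:concentration} over the dyadic $r\in[3(T_+-t),r_0]$ and apply \eqref{eq:lone} with $M=M_0$. This gives \eqref{eq:sharp}, after decreasing $c_0$.
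\end{proof}

\subsection{Large times}

\begin{proof}[Proof of Theorem \ref{thm:global}(iv)]
In this proof constants may depend on the data, but not on $\bar t$. We take $t_*$ large.

\smallskip
\noindent\textbf{Step 1: Decay on one interval.}
Let $r=\bar t/4$ and $M=4+E$. For $\rho\le1$ the hypothesis gives $\cE\le(\bar t/\rho)^{\epsilon_0}\le4(r/\rho)^{\epsilon_0}$, while $\cE\le E$ for $\rho\ge1$. So \eqref{eq:hyp1} holds for all $t\le\bar t$.

Let $t\in[\bar t/2,\bar t\,]$. The set in \eqref{eq:hyp2} lies at times $t'\ge r$, where $|\Phi_L|\lesssim r^{-1}$. Thus \eqref{eq:hyp2} holds if $t_*$ is large. For the same reason $\cE(t,x,r)\le Er^{-\sigma}\le M^{-C_*}$. Theorem \ref{thm:eps} now yields
\[
\|\Phi(t)\|_{L^\infty}\le Ht^{-a}\quad\text{on }[\bar t/2,\bar t\,],\qquad\text{where } H=2M^{C_*}.
\]

\smallskip
\noindent\textbf{Step 2: Improved decay.}
Let $\beta=a(p-2)/3$. Since $p>5$, we have $a<\beta<1$. Suppose that $t\in[\bar t,T_+)$ and that $\|\Phi(t')\|_{L^\infty}\le2Ht'^{-a}$ on $[\bar t/2,t]$. We split \eqref{eq:kirchhoff} at $|y|=R$, where $R=t^{a(p+1)/3}=t^{1-\sigma/3}\le t/2$. The first bound of Lemma \ref{lem:far} gives
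\[
\|\Phi(t)\|_{L^\infty}\lesssim t^{-1}+R^2t^{-ap}+R^{-\frac{p-2}{p+1}}\lesssim t^{-\beta}.
\]
For large $t_*$ this is at most $Ht^{-a}$. By continuity, $\|\Phi(t)\|_{L^\infty}\lesssim t^{-\beta}$ on all of $[\bar t,T_+)$. Lemma \ref{lem:local} then shows that $T_+=\infty$.

\smallskip
\noindent\textbf{Step 3: Scattering.}
By conservation of energy,
\[
\big\||\Phi(t)|^p\big\|_{L^2}\lesssim\|\Phi(t)\|_{L^\infty}^{\frac{p-1}2}\lesssim t^{-\beta/a},\qquad
\int_{\R^3}|\Phi(t)|^{2(p-1)}\,dx\lesssim t^{-\beta(p-3)} .
\]
Both bounds are integrable in time, because $\beta>a$ and $a(p-3)>1$. The first gives scattering in $\dot H^1\times L^2$ by Duhamel's formula. The second gives $\Phi\in L^{2(p-1)}([0,\infty)\times\R^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
If $T_+<\infty$, we apply Theorem \ref{thm:global}(ii). If $T_+=\infty$ and $\Phi$ does not scatter, then Theorem \ref{thm:global}(iv) and \eqref{eq:ltheta} give
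\[
t^{\epsilon_0}<\cM_{\epsilon_0}(t)\lesssim(1+A(t))^{p+1}\qquad\text{for all } t\ge t_* .
\]
Hence $A(t)\ge t^c$ for large $t$, for any $c<\epsilon_0/(p+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} T. Barker and C. Prange, Quantitative regularity for the Navier--Stokes equations via spatial concentration, \emph{Comm. Math. Phys.} 385 (2021).

\bibitem{BS} M. Beceanu and A. Soffer, Large outgoing solutions to supercritical wave equations, \emph{Int. Math. Res. Not.} (2018).

\bibitem{Bulut} A. Bulut, Blow-up criteria below scaling for defocusing energy-supercritical NLS and quantitative global scattering bounds, \emph{Amer. J. Math.} 145 (2023).

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.

\bibitem{DWZ} S. Dong, Z. Wyatt and J. Zhao, Global dynamics of a supercritical wave equation in a large data regime, arXiv:2605.15662.

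\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Scattering for radial, bounded solutions of focusing supercritical wave equations, \emph{Int. Math. Res. Not.} (2014).

\bibitem{DR} T. Duyckaerts and T. Roy, Blow-up of the critical Sobolev norm for nonscattering radial solutions of supercritical wave equations on $\R^3$, \emph{Bull. Soc. Math. France} 145 (2017).

\bibitem{DY} T. Duyckaerts and J. Yang, Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations, \emph{Anal. PDE} 11 (2018).

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak, $L_{3,\infty}$-solutions of Navier--Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003).

\bibitem{Grillakis} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, \emph{Ann. of Math.} 132 (1990).

\bibitem{Jones} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990).

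\bibitem{KM} C. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, \emph{Amer. J. Math.} 133 (2011).

\bibitem{KV} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{KS} J. Krieger and W. Schlag, Large global solutions for energy supercritical nonlinear wave equations on $\R^{3+1}$, \emph{J. Anal. Math.} 133 (2017).

\bibitem{MR} F. Merle and P. Rapha\"el, Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations, \emph{Amer. J. Math.} 130 (2008).

\bibitem{MS} J. Metcalfe and C. D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, \emph{SIAM J. Math. Anal.} 38 (2006).

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, \emph{Duke Math. J.} 139 (2007).

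\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear wave equation, arXiv:2405.19674.

\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.

\bibitem{Sogge} C. D. Sogge, \emph{Lectures on Non-Linear Wave Equations}, 2nd ed., International Press, 2008.

\bibitem{Sterbenz} J. Sterbenz, Angular regularity and Strichartz estimates for the wave equation, with an appendix by I. Rodnianski, \emph{Int. Math. Res. Not.} (2005).

\bibitem{Struwe} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation, \emph{Ann. Scuola Norm. Sup. Pisa} 15 (1988).

\bibitem{Tao16} T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system, \emph{Anal. PDE} 9 (2016).

\bibitem{Tao21} T. Tao, Quantitative bounds for critically bounded solutions to the Navier--Stokes equations, in \emph{Nine Mathematical Challenges}, Proc. Sympos. Pure Math. 104, Amer. Math. Soc., 2021.

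\end{thebibliography}

\end{document}
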